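\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{times}
\usepackage[colorlinks,citecolor=red]{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\sX}{\mathscr{X}_n}
\newcommand{\md}{\mathrm{d}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\dTV}{\mathbf{d_{TV}}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}

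\title{Poisson process approximation for the lengths of a random lattice:\\ the threshold $n^2/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how many of the shortest vectors of a Haar random lattice in $\R^n$ have lengths that are jointly Poisson. If $N\le(1-1/\log n)\,n^2/2$, the first $N$ normalized lengths are within total variation distance $O(n^{-1/10})$ of the first $N$ points of a Poisson process. If $N\ge n(n+1)/2$, the distance equals one. The proof uses the generator approach to Stein's method, with a diffusion of the spacings that can be lifted to the space of lattices. We apply the result to the Laplace spectrum of flat tori. Poisson approximation was previously known for fixed $N$ by S\"odergren (2011), and for $N\le cn$ by Klartag (2026).
\end{abstract}

\section{Introduction}

A lattice is a rigid object, and yet the short vectors of a random lattice of large dimension resemble independent random points. This observation goes back to Rogers \cite{Rogers56} and Schmidt \cite{Schmidt58}, and it has become a standard heuristic in the geometry of numbers. Since a lattice is described by finitely many parameters, the resemblance must end at some point. In this paper we locate that point for the lengths of the vectors.

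Let $L$ be a random lattice of covolume one in $\R^n$, distributed according to the Haar probability measure on $\sX:=SL_n(\R)/SL_n(\Z)$. Let $\pm x_1,\pm x_2,\ldots$ be its nonzero vectors in order of increasing length, and let $\omega_n$ be the volume of the unit ball. We study the point process
\begin{equation}\label{e:xi}
\xi:=\sum_{i\ge1}\delta_{T_i},\qquad T_i:=\tfrac12\,\omega_n|x_i|^n .
\end{equation}
We compare it with a Poisson process $\zeta$ of rate one on $(0,\infty)$, whose points are denoted by $\Gamma_1<\Gamma_2<\cdots$. The comparison is made in the total variation distance
\[
\dTV(Y,Y'):=\sup_A|\P(Y\in A)-\P(Y'\in A)|,
\]
so that it covers all statistics of the lengths at once.

S\"odergren \cite{Sodergren} proved that $(T_1,\ldots,T_N)$ converges in distribution to $(\Gamma_1,\ldots,\Gamma_N)$ when $N$ is fixed and $n\to\infty$. This raised the question of how fast $N$ may grow with $n$. Kim \cite{Kim16,Kim20} used sieve arguments to treat a growing number of vectors, in sets of volume $O(n)$. Str\"ombergsson and S\"odergren \cite{SS} reached all subexponential volumes, but for the coarse fluctuations only: they showed that the centered and rescaled counting function converges to Brownian motion. The strongest approximation of the process itself that we know of is due to Klartag \cite{KlartagPoisson}. He proved that on any set $S$ of volume at most $cn$ with $S\cap(-S)=\emptyset$, the lattice is within total variation distance $Ce^{-c'n}$ of a Poisson process. This covers $N\le cn$ lengths.

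The order $n$ is a real obstacle for these methods. They rest on mean value formulas for fewer than $n$ vectors. Moreover, any $n+1$ lattice vectors are rationally dependent, so the vectors themselves cannot be Poisson beyond that range. We show that their lengths remain Poisson for much longer. Our results are the following.

\begin{itemize}
\item The threshold is $n^2/2$ (Theorem \ref{t:main}). More precisely,
\[
\dTV\big((T_i)_{i\le N},(\Gamma_i)_{i\le N}\big)\
\begin{cases}
\le Cn^{-1/10} & \text{if } N\le (1-1/\log n)\,n^2/2,\\
=1 & \text{if } N\ge n(n+1)/2 .
\end{cases}
\]
The second statement is a count of parameters. The first says that, to leading order, there is no other obstruction.

\item The numbers of lattice vectors in up to $n^{0.47}$ spherical shells, of total volume up to $\exp(n^{0.01})$, are close in total variation to independent Poisson variables (Theorem \ref{t:counts}).

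\item For $N$ below the threshold, a typical sequence of $N$ numbers is, after rescaling, exactly the beginning of the Laplace spectrum of a flat torus of volume one (Corollary \ref{c:tori}).
\end{itemize}

We take the generator approach to Stein's method from the work of Bobrowski, Schulte and Yogeshwaran \cite{BSY}, which builds on \cite{Barbour,BarbourBrown,DST}. They consider a point process that is a functional of an underlying random structure. They solve the Stein equation of a Markov generator and evaluate the expectation of the generator by an integration by parts on the underlying space, namely the Mecke formula. A truncation removes the configurations on which the dependence is out of control. Our proof has analogues of these three steps, with $L$ as the underlying structure.

The theorems of \cite{BSY} do not apply directly. Their generator adds and removes single points, and a single vector cannot be added to a lattice. A lattice can, however, be deformed so that one length changes while almost $n^2/2$ others stay fixed. We therefore use a diffusion that moves the points of $\xi$ inside thin shells, and we lift it to $\sX$. Integration by parts then produces one error term for each short vector. These terms need not be small. The main estimate, Theorem \ref{t:ibp}(b), shows that they cancel within a shell. The numbers of points in the shells are conserved by the diffusion, and we treat them separately by coupling $L$ with linear images of itself.

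\begin{rem}
Several tools are borrowed. Lifting a vector field through the inverse of a Gram matrix is the basic device of Malliavin calculus \cite{Nualart}. Infinitesimal motions on a manifold were used in Stein's method by Meckes \cite{Meckes}. Lemma \ref{l:bochner} is the Bochner--Yano formula \cite{Yano}, and Section \ref{s:counts} uses van der Corput's differencing trick. The idea that the $n^2/2$ parameters of a quadratic form can control order $n^2$ lattice vectors is central to Klartag's sphere packing bound \cite{KlartagPacking}.
\end{rem}

Section \ref{s:prelim} collects what we need on random lattices and solves the Stein equation. Section \ref{s:counts} deals with the counts in shells. The truncation is constructed in Section \ref{s:gram} and the integration by parts is carried out in Section \ref{s:ibp}. We prove the main theorem in Section \ref{s:main} and apply it to flat tori in Section \ref{s:appl}.

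\section{Preliminaries}\label{s:prelim}

Throughout, $c$ and $C$ are positive absolute constants, and $n$ is assumed to be large. We set
\[
\ell:=\log n,\qquad k:=2\lceil n^{0.49}\rceil,\qquad D:=\frac{n(n+1)}2-1 .
\]
We write $A\lesssim B$ if $A\le \ell^CB$. A quantity is \emph{negligible} if it is $O(n^{-p})$ for every fixed $p$. Euclidean norms are denoted by $|\cdot|$, operator norms by $\|\cdot\|$, and Hilbert--Schmidt norms of operators by $\|\cdot\|_{\HS}$.

\subsection{Random lattices}

Let $\X:=(\R^n\setminus\{0\})/\pm$, and let $\eta$ be the set of pairs $\pm x$ of nonzero vectors of $L$, viewed as a point process on $\X$. For $x\in\X$ put $T_x:=\omega_n|x|^n/2$ and $u_x:=x/|x|$, which is defined up to sign. Let $\bK$ be the image on $\X$ of one half of Lebesgue measure. In the coordinates $(T_x,u_x)$, it is the product of Lebesgue measure and the uniform distribution.

We write $\eta^j_{\ne}$ for the $j$-tuples of distinct points of $\eta$, and $\eta^j_{\mathrm{ind}}$ for the linearly independent ones. The mean value formula of Siegel, Rogers and Schmidt \cite{Siegel,Rogers55,Schmidt57} states that, for $j<n$ and integrable $F$,
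\begin{equation}\label{e:siegel}
\E\sum_{\mathbf x\in\eta^j_{\mathrm{ind}}}F(\mathbf x)=\int_{\X^j}F\,\md\bK^j .
\end{equation}
We also use Rogers' moment bound \cite[Theorem 4]{Rogers56}. If $S\subset\X$ is a Borel set, $\bK(S)=v<\infty$ and $n\ge j^2/4+4$, then
\begin{equation}\label{e:rogers}
\E\,\eta(S)^j\le \E\,\zeta((0,v])^j+C\,5^{j^2/4}\,(\sqrt3/2)^n\,(2v+1)^{j-1}.
\end{equation}
Together they give an approximate multivariate Mecke formula.

\begin{lem}\label{l:mecke}
Let $j\le k$ and $\bK(S)\le e^{\sqrt n}$. If $F$ is measurable, vanishes outside $S^j$ and satisfies $|F|\le1$, then
\[
\Big|\E\sum_{\mathbf x\in\eta^j_{\ne}}F(\mathbf x)-\int_{\X^j}F\,\md\bK^j\Big|\le e^{-n/10}.
\]
\end{lem}

\begin{proof}
Let $\Delta_i\ge0$ be the expected number of linearly dependent tuples in $\eta^i_{\ne}\cap S^i$. By \eqref{e:siegel}, the left-hand side is at most $\Delta_j$, and the $i$-th factorial moment of $\eta(S)$ is $\bK(S)^i+\Delta_i$. The $j$-th moment is a combination of factorial moments with nonnegative coefficients, the last of which is one. Hence $\Delta_j$ is at most the error term in \eqref{e:rogers}, which is $(\sqrt3/2)^ne^{O(n^{0.99})}$.
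\end{proof}

\subsection{Calculus on the space of lattices}

Let $\bS$ be the space of symmetric $n\times n$ matrices of trace zero, with inner product $\ip AB=\tr(AB)$. It has dimension $D$. Fix an orthonormal basis $(E_\alpha)$ of $\bS$ and put $\kappa:=\sqrt{n(n-1)}$. For any matrix $A$ of trace zero, define
\[
\partial_AF(L):=\frac{\md}{\md s}F(e^{sA/\kappa}L)\Big|_{s=0}.
\]
The gradient $\nabla F\in\bS$ of a real function is given by $\ip{\nabla F}A=\partial_AF$ for $A\in\bS$. A \emph{field} is a map $a:\sX\to\bS$. We write $\nabla a$ for the operator $A\mapsto\partial_Aa$ on $\bS$, and we set $\dv a:=\tr\nabla a$. The invariance of Haar measure gives
\begin{equation}\label{e:div}
\E\,\dv a=0
\end{equation}
for every Lipschitz field with compact support.

\begin{lem}\label{l:bochner}
Let $a$ be a smooth field with compact support such that $a(OL)=Oa(L)O^\top$ for all $O\in SO(n)$. Then $\E(\dv a)^2\le\E\tr\big((\nabla a)^2\big)$.
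\end{lem}

\begin{proof}
Write $a_\alpha=\ip a{E_\alpha}$ and $\partial_\alpha=\partial_{E_\alpha}$. Two integrations by parts give
\[
\E(\dv a)^2=-\E\sum_{\alpha,\beta}a_\alpha\partial_\alpha\partial_\beta a_\beta
=\E\tr\big((\nabla a)^2\big)-\E\sum_{\alpha,\beta}a_\alpha[\partial_\alpha,\partial_\beta]a_\beta .
\]
We have $[\partial_A,\partial_B]=-\kappa^{-1}\partial_{[A,B]}$. The assumption on $a$ gives $\partial_Ma=\kappa^{-1}[M,a]$ for skew-symmetric $M$. Therefore
\[
-\sum_{\alpha,\beta}a_\alpha[\partial_\alpha,\partial_\beta]a_\beta
=\kappa^{-2}\sum_\beta\ip{[[a,E_\beta],a]}{E_\beta}
=\kappa^{-2}\sum_\beta\tr\big([a,E_\beta]^2\big).
\]
This is nonpositive because $[a,E_\beta]$ is skew-symmetric.
\end{proof}

When $L$ is deformed, its vectors move with it. Thus $T_x$ and $u_x$ are, locally, smooth functions on $\sX$. With $u=u_x$, define
\[
w_x:=\frac{nuu^\top-I}{\kappa}\in\bS,\qquad
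H_xA:=\frac{Auu^\top+uu^\top A-2\ip{Au}u\,uu^\top}{n-1}.
\]
Then $|w_x|=1$. The operator $(n-1)H_x$ is the orthogonal projection of $\bS$ onto $\{uz^\top+zu^\top:z\perp u\}$, a space of dimension $n-1$. From $\partial_Ax=Ax/\kappa$ we obtain
\begin{equation}\label{e:calc}
\nabla\log T_x=w_x,\qquad \nabla w_x=H_x,\qquad \dv w_x=1 .
\end{equation}
Since $SO(n)$ acts irreducibly on $\bS$, a uniformly distributed direction $u_x$ satisfies
\begin{equation}\label{e:iso}
\E\ip{A}{w_x}^2=|A|^2/D,\qquad A\in\bS .
\end{equation}

\subsection{Stein's method for uniform points}\label{ss:stein}

Let $0<v_0<\cdots<v_J$ and $I_b:=(v_{b-1},v_b]$. Given the numbers of points of $\zeta$ in these intervals, the points are independent and uniform in their intervals. We solve a Stein equation for this conditional law.

Fix $\bm=(m_1,\ldots,m_J)$ with nonnegative integer entries. Divide $\{1,\ldots,\sum_bm_b\}$ into consecutive blocks $\mathcal I_b$ of sizes $m_b$. Let $\Omega_\bm$ be the set of nondecreasing sequences $t=(t_i)$ with $t_i\in[v_{b-1},v_b]$ for $i\in\mathcal I_b$, and let $\pi_\bm$ be the uniform distribution on $\Omega_\bm$. For a polynomial $g$ and $i\in\mathcal I_b$, put
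\begin{equation}\label{e:Phi}
\Phi_i(t):=\frac2{m_b}\sum_{j\in\mathcal I_b}K_b(t_i,t_j)\,\partial_jg(t),\qquad
K_b(s,s'):=(s\wedge s'-v_{b-1})(v_b-s\vee s').
\end{equation}
Our generator is $\mathcal Lg:=\sum_i\partial_i\Phi_i$. It describes independent Wright--Fisher diffusions of the spacings in the different intervals.

\begin{lem}\label{l:stein}
Let $h$ be a polynomial with $|h|\le1$ on $\Omega_\bm$. There is a polynomial $g$ with $\mathcal Lg=h-\pi_\bm(h)$ such that, for all $t\in\Omega_\bm$ and all real numbers $\theta_i$,
\begin{equation}\label{e:steinbd}
\Big(\sum_i\theta_i\Phi_i(t)\Big)^2\le5\sum_{b:\,m_b\ge1}\frac{|I_b|}{m_b}\int_{I_b}\Big(\sum_{i\in\mathcal I_b:\ t_i\le s}\theta_i\Big)^2\md s .
\end{equation}
In particular, $|\Phi_i|\le3|I_b|$ for $i\in\mathcal I_b$.
\end{lem}

\begin{proof}
Consider a block with $m=m_b\ge1$, and number its points $1,\ldots,m$. On the sphere of radius $\sqrt{2m}$ in $\mathbb C^{m+1}$, define
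\[
t_i:=v_{b-1}+\frac{|I_b|}{2m}\big(|z_1|^2+\cdots+|z_i|^2\big).
\]
This map sends the uniform distribution on the sphere to the law of uniform order statistics on $I_b$. The spherical gradient and Laplacian satisfy
\[
\nabla t_i\cdot\nabla t_j=\frac2mK_b(t_i,t_j),\qquad
\Delta t_j=\frac2m\big(j|I_b|-(m+1)(t_j-v_{b-1})\big)=\frac2m\sum_i\partial_i\big[K_b(t_i,t_j)\big].
\]
Hence $\mathcal L$ is the Laplacian of the product of these spheres, acting on functions of $t$.

This product has Ricci curvature one. By the reverse local Poincar\'e inequality \cite[Theorem 4.7.2]{BGL}, its heat semigroup satisfies $|\nabla P_sh|\le(e^{2s}-1)^{-1/2}$. Define
\[
g:=-\int_0^\infty\big(P_sh-\pi_\bm(h)\big)\,\md s .
\]
Then $\mathcal Lg=h-\pi_\bm(h)$ and $|\nabla g|\le\pi/2$. Since $\mathcal L$ does not increase degrees, $g$ is a polynomial in $t$.

Finally, $\sum_i\theta_i\Phi_i=\nabla g\cdot\sum_i\theta_i\nabla t_i$. For $s$ uniform on $I_b$, the covariance of $\ind\{t_i\le s\}$ and $\ind\{t_j\le s\}$ is $K_b(t_i,t_j)/|I_b|^2$. Bounding a variance by a second moment, we get
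\[
\Big|\sum_{i\in\mathcal I_b}\theta_i\nabla t_i\Big|^2\le\frac{2|I_b|}{m_b}\int_{I_b}\Big(\sum_{i\in\mathcal I_b:\ t_i\le s}\theta_i\Big)^2\md s .
\]
Gradients from different blocks are orthogonal, so \eqref{e:steinbd} follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{Approximation for counts via coupling}\label{s:counts}

In this section we treat the quantities that $\mathcal L$ conserves. Their means may be far larger than the number of moments at our disposal. Moments then control the characteristic function only at low frequencies. To reach the other frequencies, we compare two nearby linear images of $L$.

\begin{thm}\label{t:counts}
Let $B_1,\ldots,B_J$ be disjoint Borel subsets of $(0,\exp(n^{0.01})]$, where $J\le n^{0.47}$. Then, for $n$ large enough,
\[
\dTV\big((\xi(B_b))_{b\le J},(\zeta(B_b))_{b\le J}\big)\le\exp(-n^{0.48}).
\]
\end{thm}

In its range of volumes, this upgrades the central limit theorem of \cite{SS} for shells to an approximation in total variation.

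\begin{proof}
Let $\phi:\X\to\mathbb C$ be measurable, of modulus one, and equal to one outside a set of finite measure. Put
\[
F_\phi(L):=\prod_{x\in\eta}\phi(x),\qquad \Psi(\phi):=\exp\int_\X(\phi-1)\,\md\bK .
\]
Then $\Psi(\phi)$ is the mean of the same product over a Poisson process with intensity measure $\bK$. We have $|\Psi(\phi)|=\exp(-\|\phi-1\|_2^2/2)$, where the norm is that of $L^2(\bK)$.

\medskip\noindent\textbf{Step 1: Low frequencies.}
We claim that there is an absolute constant $c_0>0$ such that
\begin{equation}\label{e:low}
|\E F_\phi-\Psi(\phi)|\le3e^{-k}\qquad\text{if }\ \bK(\phi\ne1)\le e^{\sqrt n}\ \text{ and }\ \|\phi-1\|_2^2\le c_0k .
\end{equation}
Write $\phi=e^{if}$ with $|f|\le\pi$, so that $\|f\|_2^2\le3c_0k$. Let $Y:=\sum_{x\in\eta}f(x)-\int f\,\md\bK$, and let $Y'$ be its Poisson counterpart. Expand $Y^j$ into sums over tuples of distinct points. Lemma \ref{l:mecke} gives, for $j\le k$,
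\[
|\E Y^j-\E Y'^j|\le(\pi k+\pi e^{\sqrt n})^je^{-n/10}\le e^{-n/20}.
\]
Since $k$ is even, the Laplace functional of the Poisson process shows that
\[
\E Y'^k/k!\le e^{-2k}\,\E\cosh(e^2Y')\le \exp(-2k+C\|f\|_2^2)\le e^{-k}
\]
if $c_0$ is small. The Taylor polynomial of $e^{iy}$ of degree $k-1$ has error at most $y^k/k!$, and \eqref{e:low} follows.

\medskip\noindent\textbf{Step 2: High frequencies.}
Suppose now that $\phi(x)$ depends only on $T_x$, that it equals one for $T_x>\exp(n^{0.01})$, and that $\|\phi-1\|_2^2>c_0k$. Then $|\Psi(\phi)|\le e^{-c_0k/2}$. We show that $|\E F_\phi|\le e^{-ck}$ as well.

Let $m=\lfloor n/2\rfloor$. For $s\ge0$ and $\epsilon\in\{\pm1\}^m$, let
\[
M_\epsilon:=\diag(e^{s\epsilon_1},e^{-s\epsilon_1},\ldots,e^{s\epsilon_m},e^{-s\epsilon_m})\in SL_n(\R),
\]
with a further diagonal entry $1$ if $n$ is odd. As $\phi$ is radial, the distance $\|\phi\circ M_\epsilon-\phi\circ M_{\epsilon'}\|_2$ depends only on $s$ and on the Hamming distance $j$ between $\epsilon$ and $\epsilon'$. Denote it by $d_s(j)$. It is continuous in $s$ and vanishes at $s=0$. For $j\ge1$ it tends to $\sqrt2\,\|\phi-1\|_2$ as $s\to\infty$, because the overlap of the two ellipsoids that carry $\phi\circ M_\epsilon-1$ and $\phi\circ M_{\epsilon'}-1$ tends to zero.

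Let $\mathcal J$ be the set of even integers in $[m/3,2m/3]$, and choose $s$ such that $\max_{j\in\mathcal J}d_s(j)^2=c_0k$. If $j,j'\in\mathcal J$, then $j/2\le j'\le m-j/2$. Two sign vectors at distance $j$ therefore have a third one at distance $j'$ from both, and $d_s(j)\le2d_s(j')$. It follows that
\[
c_0k/4\le d_s(j)^2\le c_0k\qquad\text{for all }j\in\mathcal J .
\]

Let $\epsilon,\epsilon'$ be uniform among the sign vectors with an even number of minus signs, independent of each other and of $L$. By Hoeffding's inequality, their distance lies in $\mathcal J$ with probability at least $1-e^{-cn}$. Each $M_\epsilon L$ has the law of $L$. Jensen's inequality, applied to the average over $\epsilon$ given $L$, yields
\[
|\E F_\phi|^2\le\E\big\{F_\phi(M_\epsilon L)\overline{F_\phi(M_{\epsilon'}L)}\big\}\le e^{-c_0k/8}+3e^{-k}+e^{-cn}.
\]
In the last step we applied \eqref{e:low} to the function $(\phi\circ M_\epsilon)\overline{(\phi\circ M_{\epsilon'})}$.

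\medskip\noindent\textbf{Step 3: Inversion.}
By Steps 1 and 2, the characteristic functions of the two count vectors differ by at most $e^{-ck}$ everywhere. By Fourier inversion, so do their probability mass functions. With $R:=\lceil2\exp(n^{0.01})\rceil$, the total variation distance is at most
\[
(R+1)^Je^{-ck}+\P\big(\zeta((0,\exp(n^{0.01})])>R\big)\le\exp(-n^{0.48}).\qedhere
\]
\end{proof}

\section{Truncation via the Gram matrix}\label{s:gram}

By \eqref{e:calc}, a family of lengths can be moved independently when the vectors $w_x$ are linearly independent. We need a quantitative form of this for almost $D$ vectors. Put
\[
\delta:=\frac1{10\ell},\qquad V:=(1-5\delta)D,\qquad V_j:=V+j\delta D\quad(j=1,2,3),\qquad \lambda:=\ell^{-12},\qquad\Lambda:=\ell^{20}.
\]
Let $G_{xy}:=\ip{w_x}{w_y}$, and let $G[v]$ be the matrix $(G_{xy})$ indexed by the points $x\in\eta$ with $T_x\le v$.

\begin{prop}\label{p:gram}
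Outside an event of negligible probability, the spectrum of $G[V_3]$ lies in $[\lambda/2,2\Lambda]$.
\end{prop}

We shall use the matrix Chernoff inequality \cite[Theorem 1.1]{Tropp} in the following form. If $X_i$ are independent positive semidefinite $d\times d$ matrices with $\|X_i\|\le R$, then
\begin{equation}\label{e:chernoff}
\P\Big(\Big\|\sum_iX_i\Big\|\ge s\Big)\le d\,e^{-s/R}\qquad\text{for }s\ge e^2\Big\|\sum_i\E X_i\Big\| .
\end{equation}

\begin{proof}[Proof of Proposition \ref{p:gram}]
\textbf{Step 1: Independent directions.}
Let $m\le(1-\delta)D$. Let $w_1,\ldots,w_m$ be formed from independent uniform directions, and let $G$ be their Gram matrix. We claim that
\begin{equation}\label{e:iid}
\P(\|G\|\ge s)\le De^{-s}\quad(s\ge e^2),\qquad \P(\lambda_{\min}(G)<\lambda)\le e^{-\ell^2/2}.
\end{equation}
The first bound follows from \eqref{e:iso} and \eqref{e:chernoff} with $X_i=w_i\otimes w_i$.

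For the second, divide the indices into at most $2\ell^9$ groups, each of size at most $D\ell^{-9}$. Fix a group $\mathcal G$ and condition on the vectors outside it. Let $\Pi$ be the projection onto the orthogonal complement of their span, and put $z_i:=\Pi w_i$ for $i\in\mathcal G$. The rank of $\Pi$ is at least $\delta D$, so $\E|z_i|^2\ge\delta$ by \eqref{e:iso}. Also, $|z_i|^2$ is a $C$-Lipschitz function of the direction. By concentration on the sphere \cite[Theorem 5.1.4]{Vershynin}, we have $|z_i|^2\ge\delta/2$ with probability at least $1-2e^{-c\delta^2n}$.

We bound the off-diagonal inner products by decoupling. Fix a partition $\mathcal G=\mathcal G_1\cup\mathcal G_2$ and condition also on the vectors in $\mathcal G_1$. By the first bound in \eqref{e:iid}, the Gram matrix of $(z_i)_{i\in\mathcal G_1}$ has norm at most $\ell^2$, except with probability $De^{-\ell^2}$. In that case the columns
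\[
y_j:=(\ip{z_i}{z_j})_{i\in\mathcal G_1}=(\ip{z_i}{w_j})_{i\in\mathcal G_1},\qquad j\in\mathcal G_2,
\]
are independent, and \eqref{e:iso} gives $\|\sum_j\E y_jy_j^\top\|\le\ell^{-7}$.

Write a uniform direction as a normalized Gaussian vector. Since $z_i$ has trace zero and $|z_i|\le1$, the Hanson--Wright inequality \cite[Theorem 6.2.1]{Vershynin} gives $|\ip{z_i}{w_j}|\le C\ell^2/n$ with probability at least $1-3e^{-\ell^2}$. When all these bounds hold, $|y_j|^2\le R:=C\ell^{-5}$. We apply \eqref{e:chernoff} to $y_jy_j^\top\ind\{|y_j|^2\le R\}$ with $s=R\ell^2$. This shows that
\begin{equation}\label{e:block}
\big\|(\ip{z_i}{z_j})_{i\in\mathcal G_1,\,j\in\mathcal G_2}\big\|\le C\ell^{-3/2}
\end{equation}
with probability at least $1-n^Ce^{-\ell^2}$.

Label $\mathcal G$ by distinct elements of a vector space over $\mathbb F_2$ of size at most $2|\mathcal G|$. Each linear form on this space defines a partition of $\mathcal G$, and any two distinct indices are separated by exactly half of these partitions. The off-diagonal part of the Gram matrix of $(z_i)_{i\in\mathcal G}$ is thus twice the average of its bipartite parts. If \eqref{e:block} holds for all these partitions, its norm is at most $C\ell^{-3/2}\le\delta/4$. Consequently, with probability at least $1-n^Ce^{-\ell^2}$, every group satisfies
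\[
\Big|\sum_{i\le m}c_iw_i\Big|^2\ge\Big|\sum_{i\in\mathcal G}c_iz_i\Big|^2\ge\frac\delta4\sum_{i\in\mathcal G}c_i^2\qquad\text{for all }(c_i)\in\R^m .
\]
Averaging over the groups gives $\lambda_{\min}(G)\ge\delta/(8\ell^9)\ge\lambda$. This proves \eqref{e:iid}.

\medskip\noindent\textbf{Step 2: Transfer to the lattice.}
Let $\mathsf C_r$ be the Chebyshev polynomial of degree $r:=\lceil\ell^{35/2}\rceil$, and put
\[
p(s):=\mathsf C_r\Big(\frac{\Lambda+\lambda-2s}{\Lambda-\lambda}\Big)^2\ge0 .
\]
Recall that $\mathsf C_r(\cosh y)=\cosh(ry)$, and note that $r\sqrt{\lambda/\Lambda}\sim\ell^{3/2}$. Hence $p\le1$ on $[\lambda,\Lambda]$, $p\le\exp(C\ell^{3/2})$ on $[0,\lambda]$, and $p(s)\le s^{2r}$ for $s\ge\Lambda$. In the other direction, $p\ge\exp(\ell^{3/2})$ outside $[\lambda/2,2\Lambda]$.

In the setting of Step 1 we always have $\|G\|\le m$, so \eqref{e:iid} gives
\[
\E\tr p(G)\le D\big(1+e^{C\ell^{3/2}-\ell^2/2}+D^{2r+1}e^{-\Lambda}\big)\le2D .
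\]
Now let $m$ be Poisson with mean $V_3=(1-2\delta)D$. The event $m>(1-\delta)D$ has probability at most $e^{-c\delta^2D}$, and $\tr p(G)\le m(e^{C\ell^{3/2}}+m^{2r})$ in all cases. By the Cauchy--Schwarz inequality, this event contributes $o(1)$ to $\E\tr p(G)$.

Finally, $\tr p(G[V_3])$ is a linear combination of sums over $\eta^j_{\ne}$, $j\le2r$, with summands bounded by one. The absolute values of the coefficients add up to at most $(Cr)^{2r}$. By Lemma \ref{l:mecke}, its mean differs by $o(1)$ from the Poisson mean just computed. Thus $\E\tr p(G[V_3])\le3D$. By Markov's inequality, the exceptional event has probability at most $3D\exp(-\ell^{3/2})$.
\end{proof}

We turn Proposition \ref{p:gram} into a smooth cutoff. For a function $\sigma:[0,\infty)\to[0,1]$ with bounded support, define the matrix $G^\sigma$, indexed by $\eta$, by
\[
G^\sigma_{xx}:=1,\qquad G^\sigma_{xy}:=\sigma(T_x)\,G_{xy}\,\sigma(T_y)\quad(x\ne y).
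\]
It is the identity outside a finite block. If $\sigma$ vanishes on $[v,\infty)$, this block is $\Sigma G[v]\Sigma+I-\Sigma^2$, where $\Sigma:=\diag(\sigma(T_x))$. So an interval that contains $1$ and the spectrum of $G[v]$ also contains the spectrum of $G^\sigma$.

Fix smooth functions $\sigma,\tau,\varphi$ with values in $[0,1]$ such that
\begin{itemize}
\item $\sigma=1$ on $[0,V_1]$ and $\sigma=0$ on $[V_2,\infty)$, with $|s\sigma'(s)|\lesssim1$;
\item $\tau=1$ on $[0,V_2]$ and $\tau=0$ on $[V_3,\infty)$, with $|s\tau'(s)|\lesssim1$;
\item $\varphi=1$ on $[\lambda/2,2\Lambda]$ and $\varphi=0$ outside $[\lambda/4,4\Lambda]$, with $|\varphi'|\lesssim1$.
\end{itemize}
Our cutoff is
\[
\psi:=\det\varphi(G^\tau).
\]
It is a smooth, rotation invariant function from $\sX$ to $[0,1]$. Let $N_*:=\xi((0,V_3])$.

\begin{lem}\label{l:cutoff}
\begin{enumerate}
\item[(a)] The support of $\psi$ is compact. On it, the spectra of $G[V_2]$ and $G^\sigma$ lie in $[\lambda/4,4\Lambda]$. In particular, there are then at most $D$ points with $T_x\le V_2$, and no two of them are proportional.
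\item[(b)] We have $|\nabla\psi|\le(n+N_*)^C\,\ind\{\psi<1\}$. For each fixed $p$, the expectation $\E\{(n+N_*)^p\,\ind\{\psi<1\}\}$ is negligible.
\end{enumerate}
\end{lem}

\begin{proof}
On the support of $\psi$, the spectrum of $G^\tau$ lies in $[\lambda/4,4\Lambda]$. The same then holds for its principal submatrix $G[V_2]$, and hence for $G^\sigma$. So the $w_x$ with $T_x\le V_2$ are linearly independent. Since $w_{2x}=w_x$, this forces $2^nT_1>V_2$, and Mahler's criterion gives compactness.

The gradient of $\psi$ vanishes where $\psi$ takes its maximal value $1$. Elsewhere the bound follows from Weyl's inequality, because the entries of $G^\tau$ have gradients of norm $\lesssim1$. By Proposition \ref{p:gram}, $\P(\psi<1)$ is negligible. The last claim now follows from \eqref{e:rogers} and the Cauchy--Schwarz inequality.
\end{proof}

\section{Integration by parts for the lengths}\label{s:ibp}

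We work in a neighborhood of the support of $\psi$ on which $G^\sigma$ is invertible. For $x\in\eta$ with $T_x<V_1$, define
\begin{equation}\label{e:dual}
w_x^*:=\sum_{y\in\eta}\big((G^\sigma)^{-1}\big)_{xy}\,\sigma(T_y)\,w_y,\qquad r_x:=w_x^*-w_x,\qquad e_x:=\dv r_x=\dv w_x^*-1 .
\end{equation}
Because of the weights $\sigma(T_y)$, these objects remain smooth when a vector crosses the level $V_2$. From the definition of $G^\sigma$,
\begin{equation}\label{e:biorth}
\ip{w_x^*}{w_y}=\ind\{x=y\}\qquad\text{if }T_x,T_y<V_1 .
\end{equation}
Thus $w_x^*$ increases $\log T_x$ at unit speed and fixes all other lengths below $V_1$. We abbreviate $w_i^*:=w^*_{x_i}$ and $e_i:=e_{x_i}$. The next theorem takes the place of the Mecke formula in the arguments of \cite{BSY}, and the $e_i$ are its error terms.

\begin{thm}\label{t:ibp}
\begin{enumerate}
\item[(a)] In the setting of Section \ref{ss:stein}, let $v_J=V$, let $g$ be a polynomial, and let $\Phi$ be given by \eqref{e:Phi}. Let $U_\bm$ be the event that $\xi((0,v_0])=0$ and $\xi(I_b)=m_b$ for all $b$. On this event put $T:=(T_i)_{T_i\le V}\in\Omega_\bm$ and $a:=\sum_i\Phi_i(T)\,w_i^*/T_i$. Then
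\[
\E\big\{\ind_{U_\bm}\psi\,\mathcal Lg(T)\big\}
=-\E\Big\{\ind_{U_\bm}\psi\sum_i\Phi_i(T)\frac{e_i}{T_i}\Big\}-\E\big\{\ind_{U_\bm}\ip{\nabla\psi}a\big\}.
\]
\item[(b)] Let $I=(v,s]$ with $1/n\le v<s\le\min\{2v,V\}$. Then
\[
\E\Big\{\psi^2\Big(\sum_{i:\,T_i\in I}\frac{e_i}{T_i}\Big)^2\Big\}\lesssim\frac{|I|}{v^2}+\frac{\sqrt{1+|I|}}{nv}.
\]
\end{enumerate}
\end{thm}

The proof requires some deterministic bounds.

\begin{lem}\label{l:det}
At every lattice in the support of $\psi$, and for every real vector $z=(z_x)_{T_x\le V_2}$,
\begin{equation}\label{e:H}
\Big\|\sum_xz_xH_x\Big\|\lesssim\frac{|z|}n .
\end{equation}
If moreover $z_x=0$ whenever $T_x\ge V_1$, then
\begin{equation}\label{e:det}
\Big|\sum_xz_xw_x^*\Big|\lesssim|z|,\qquad\Big\|\sum_xz_x\nabla r_x\Big\|_{\HS}\lesssim|z|,\qquad\Big|\sum_xz_xe_x\Big|\lesssim n|z| .
\end{equation}
\end{lem}

\begin{proof}
Define $WA:=(\ip A{w_x})_{T_x\le V_2}$ for $A\in\bS$. Then $WW^\top=G[V_2]$, so $\|W\|\lesssim1$. For $A,B\in\bS$,
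\[
\frac{n-1}2\sum_xz_x\ip{H_xA}B=\tr(AMB)-\frac{\kappa^2}{n^2}\sum_xz_x(WA)_x(WB)_x,
\]
where
\[
M:=\sum_xz_xu_xu_x^\top=\frac\kappa nW^\top z+\frac1n\Big(\sum_xz_x\Big)I .
\]
There are at most $D\le n^2$ indices, so $\|M\|\lesssim|z|$. Both terms on the right are therefore $\lesssim|z||A||B|$ in absolute value. This proves \eqref{e:H}.

Next, consider the linear maps
\[
A\mapsto(\partial_AW)^\top z,\qquad A\mapsto(\partial_AW)B,\qquad A\mapsto(\partial_A\Sigma)z .
\]
The first is $\sum_xz_xH_x$. By \eqref{e:H} it has operator norm $\lesssim|z|/n$, and by duality the second has operator norm $\lesssim|B|/n$. As $\dim\bS\le n^2$, their Hilbert--Schmidt norms are $\lesssim|z|$ and $\lesssim|B|$. The third map is $\diag(T_x\sigma'(T_x)z_x)W$, which has Hilbert--Schmidt norm $\lesssim|z|$.

Points with $T_y\ge V_2$ contribute neither to \eqref{e:dual} nor to its derivative. So we may write
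\[
\sum_xz_xw_x^*=W^\top\Sigma\,\big(\Sigma WW^\top\Sigma+I-\Sigma^2\big)^{-1}z .
\]
All the factors have operator norm $\lesssim1$, which gives the first bound in \eqref{e:det}. Now differentiate with $z$ held fixed. We obtain a bounded number of terms. Each consists of one of the three maps above, formed with a vector of norm $\lesssim|z|$, followed by an operator of norm $\lesssim1$. Together with $\|\sum_xz_xH_x\|_{\HS}\lesssim|z|$, this gives the second bound. The third follows on taking the trace.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ibp}]
(a) Let $\rho:=\min_{x,b}|T_x-v_b|$. Almost surely $\rho>0$ and the $T_i$ are distinct. The set $U:=U_\bm\cap\{\rho>0\}$ is open, and its boundary lies in $\{\rho=0\}$. On $U$,
\[
a=\sum_{b:\,m_b\ge1}\frac2{m_b}\sum_{x:\,T_x\in I_b}\ \sum_{j\in\mathcal I_b}K_b(T_x,T_j)\,\partial_jg(T)\,\frac{w_x^*}{T_x}.
\]
The ordered lengths are locally Lipschitz functions of the lattice. Hence $\psi a$ is locally Lipschitz on $U$, also where two lengths coincide. By \eqref{e:calc}, \eqref{e:dual} and \eqref{e:biorth}, almost everywhere
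\begin{equation}\label{e:diva}
\dv a=\sum_i\Big(T_i\,\partial_i\frac{\Phi_i}{T_i}+\frac{\Phi_i}{T_i}(1+e_i)\Big)=\mathcal Lg(T)+\sum_i\Phi_i\frac{e_i}{T_i}.
\end{equation}

It remains to check that there is no boundary term. By \eqref{e:biorth}, $\ip a{\nabla T_i}$ equals $\Phi_i(T)$ if $T_i\le V$, and it vanishes if $V<T_i<V_1$. The kernel $K_b$ vanishes at the endpoints of $I_b$. Therefore $|\ip a{\nabla\rho}|\le C'\rho$ almost everywhere on $\{\rho<1\}$, where $C'$ may depend on $g$ and $n$.

For $\gamma>0$ let $\chi_\gamma:=\min\{1,(\rho/\gamma-1)_+\}$. The field $\ind_U\chi_\gamma\psi a$ is Lipschitz and has compact support, so \eqref{e:div} applies to it. As $\gamma\to0$, the term $\psi\ip a{\nabla\chi_\gamma}$ stays bounded and tends to zero almost everywhere on $U$. The function $\dv(\psi a)$ is bounded on $U$. Dominated convergence gives $\E\{\ind_U\dv(\psi a)\}=0$, and (a) follows from \eqref{e:diva}.

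\medskip
(b) Choose a smooth function $\beta$ with values in $[0,1/v]$ and support in the interior of $I$, which equals $1/t$ on $I$ outside a set of measure at most $n^{-6}$. We can arrange that $|\beta'|\le n^C$ and $\int|t\beta'(t)|\,\md t\le C$. By the last bound in \eqref{e:det} and by \eqref{e:siegel},
\[
\E\Big\{\psi^2\Big(\sum_{x:\,T_x\in I}\big(T_x^{-1}-\beta(T_x)\big)e_x\Big)^2\Big\}\lesssim\frac{n^2\,n^{-6}}{v^2}\le\frac1{nv}.
\]
So we may replace $1/T_x$ by $\beta_x:=\beta(T_x)$. We may also ignore negligible errors, since $1/(nv)\ge n^{-3}$.

Put $\dot\beta_x:=T_x\beta'(T_x)$ and $Z:=\sum_x\beta_x^2\le\xi(I)/v^2$. Consider the field $q:=\sum_x\beta_xr_x$. By \eqref{e:biorth},
\begin{equation}\label{e:rw}
\ip{r_x}{w_x}=0,\qquad\ip{r_x}{w_y}=-G_{xy}\quad(x\ne y).
\end{equation}
We have $\nabla q=P+Q$, where
\[
PA:=\sum_x\dot\beta_x\ip A{w_x}\,r_x,\qquad Q:=\sum_x\beta_x\nabla r_x .
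\]
By \eqref{e:rw}, $\tr P=0$. Thus $\dv q=\sum_x\beta_xe_x$, which is the sum we want to bound.

Apply Lemma \ref{l:bochner} to $\psi q$. On the support of $\psi$, both $|q|$ and $\|\nabla q\|_{\HS}$ are at most $n^C$. By Lemma \ref{l:cutoff}(b), all terms that contain $\nabla\psi$ are negligible. Up to a negligible error, we obtain
\begin{equation}\label{e:three}
\E\big\{\psi^2(\dv q)^2\big\}\le E_1+2E_2+E_3,
\end{equation}
with
\[
E_1:=\E\{\psi^2\tr Q^2\},\qquad E_2:=\E\{\psi^2\tr QP\},\qquad E_3:=\E\{\psi^2\tr P^2\}.
\]

For the first term, \eqref{e:det} gives $|\tr Q^2|\le\|Q\|_{\HS}^2\lesssim Z$. Hence $E_1\lesssim|I|/v^2$.

For the second term, note that $\tr QP=\sum_x\dot\beta_x\ip{w_x}{Qr_x}$. Differentiating \eqref{e:biorth} gives $\ip{w_x}{\partial_Aw_y^*}=-\ip{H_xA}{w_y^*}$, and so
\[
\ip{w_x}{QA}=-\Big\langle H_xA,\sum_y\beta_yw_y^*\Big\rangle-\Big\langle w_x,\sum_y\beta_yH_yA\Big\rangle .
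\]
By Lemma \ref{l:det}, this is $\lesssim|A|\sqrt Z/n$ in absolute value. Since $|r_x|\lesssim1$, we get
\[
E_2\lesssim\frac1{nv}\,\E\Big\{\psi^2\sqrt{\xi(I)}\sum_x|\dot\beta_x|\Big\}
\le\frac1{nv}\Big(\E\sum_x|\dot\beta_x|\Big)^{1/2}\Big(\E\Big\{\psi^2\xi(I)\sum_x|\dot\beta_x|\Big\}\Big)^{1/2}.
\]
On the support of $\psi$, any two distinct points with $T_x,T_y\in I$ are linearly independent. So \eqref{e:siegel} with $j=1,2$ bounds the two expectations by $C$ and $C(1+|I|)$. Thus $E_2\lesssim\sqrt{1+|I|}/(nv)$.

For the third term, \eqref{e:rw} gives $\tr P^2=\sum_{x\ne y}\dot\beta_x\dot\beta_yG_{xy}^2$. On the support of $\psi$ we may restrict this sum to $\eta^2_{\mathrm{ind}}$. After that, Lemma \ref{l:cutoff}(b) lets us remove the factor $\psi^2$ at a negligible cost. By \eqref{e:siegel} and \eqref{e:iso},
\[
\E\sum_{(x,y)\in\eta^2_{\mathrm{ind}}}\dot\beta_x\dot\beta_yG_{xy}^2=\frac1D\Big(\int t\beta'(t)\,\md t\Big)^2=\frac1D\Big(\int\beta(t)\,\md t\Big)^2\le\frac{|I|^2}{Dv^2}\le\frac{|I|}{v^2}.
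\]
Substituting the three bounds into \eqref{e:three} proves (b).
\end{proof}

\section{Approximation for the length process}\label{s:main}

We can now prove the main result.

\begin{thm}\label{t:main}
There is an absolute constant $C$ such that the following holds for all $n\ge3$.
\begin{enumerate}
\item[(i)] If $v$ and $N$ are at most $(1-1/\log n)\,n^2/2$, then
\[
\dTV\big(\xi\cap(0,v],\zeta\cap(0,v]\big)\le Cn^{-1/10}\quad\text{and}\quad
\dTV\big((T_i)_{i\le N},(\Gamma_i)_{i\le N}\big)\le Cn^{-1/10}.
\]
\item[(ii)] If $N\ge n(n+1)/2$, then $\dTV\big((T_i)_{i\le N},(\Gamma_i)_{i\le N}\big)=1$.
\end{enumerate}
\end{thm}

\begin{rem}
\begin{enumerate}
\item If $N/n^2\to\alpha$, the distance tends to zero for $\alpha<1/2$ and to one for $\alpha>1/2$. We do not describe the transition inside the window left between (i) and (ii).
\item For $N\le cn$, the error bound of \cite{KlartagPoisson} is exponentially small, and it covers the directions as well. The gain in Theorem \ref{t:main} is in the range of $N$. The exponent $1/10$ has not been optimized.
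\item The bounds of \cite{BSY} hold in the Kantorovich--Rubinstein distance, which is stronger than total variation. We make no claim about that distance.
\end{enumerate}
\end{rem}

\begin{proof}[Proof of Theorem \ref{t:main}]
We start with (ii). Write $L=M\Z^n$ and $S=M^\top M$. For some $z_1,\ldots,z_N\in\Z^n\setminus\{0\}$ we have $T_i=\frac12\omega_n\ip{Sz_i}{z_i}^{n/2}$. The matrix $S$ ranges over a manifold of dimension $D<N$. Thus $(T_i)_{i\le N}$ lies in a countable union of smooth images of this manifold, which is a Lebesgue null set in $\R^N$. On the other hand, $(\Gamma_i)_{i\le N}$ has a density.

For (i), we may assume that $n$ is large. Since $V\ge(1-1/(2\ell))\,n^2/2$, we have $v\le V$, and $\P(\Gamma_N>V)$ is negligible. Both claims therefore follow from
\begin{equation}\label{e:goal}
\dTV\big(\xi\cap(0,V],\zeta\cap(0,V]\big)\le Cn^{-1/10}.
\end{equation}

\noindent\textbf{Step 1: Reduction to fixed counts.}
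Let $J:=\lceil n^{0.45}\rceil$ and $v_b:=(1+\varepsilon)^b/n$, where $\varepsilon$ is chosen so that $v_J=V$. Then $1/J\le\varepsilon\lesssim1/J$ and $|I_b|=\varepsilon v_{b-1}$. Let $\mathcal M$ be the finite set of all $\bm$ such that $\sum_bm_b\le D$, and $m_b\ge|I_b|/2$ whenever $|I_b|\ge\ell^2$. For $\bm\in\mathcal M$,
\begin{equation}\label{e:ratio}
|I_b|/m_b\le\ell^2\qquad\text{whenever }m_b\ge1 .
\end{equation}

With probability at least $1-2/n$, the process $\zeta$ has no point in $(0,v_0]$ and its counts in $I_1,\ldots,I_J$ form a vector $\bm\in\mathcal M$. Given $\bm$, its points in $(v_0,V]$ have law $\pi_\bm$. Apply Theorem \ref{t:counts} to the sets $(0,v_0],I_1,\ldots,I_J$, and recall that $\P(\psi<1)$ is negligible. This gives
\begin{equation}\label{e:reduce}
\dTV\big(\xi\cap(0,V],\zeta\cap(0,V]\big)\le\frac Cn+\sup_h\Big|\sum_{\bm\in\mathcal M}\E\big\{\ind_{U_\bm}\psi\,\big(h_\bm(T)-\pi_\bm(h_\bm)\big)\big\}\Big|,
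\end{equation}
where $h=(h_\bm)$ ranges over the families of measurable functions $h_\bm:\Omega_\bm\to[-1,1]$. Each summand is the integral of $h_\bm$ against a finite signed measure on the compact set $\Omega_\bm$. So the supremum does not change if we restrict it to continuous functions, and then to polynomials.

\medskip\noindent\textbf{Step 2: The generator bound.}
Given such polynomials, Lemma \ref{l:stein} provides $g_\bm$ with $\mathcal Lg_\bm=h_\bm-\pi_\bm(h_\bm)$. Apply Theorem \ref{t:ibp}(a) to each $g_\bm$, and note that the events $U_\bm$ are disjoint.

Lemma \ref{l:stein} gives $|\Phi_i|/T_i\le3$. By \eqref{e:det} we then have $|a|\lesssim n$, uniformly in $h$ and $\bm$. So the terms that contain $\nabla\psi$ have a negligible sum, by Lemma \ref{l:cutoff}(b).

For the other terms we use \eqref{e:steinbd} with $\theta_i=e_i/T_i$, followed by \eqref{e:ratio} and the Cauchy--Schwarz inequality. Their sum is $\lesssim\sqrt{\mathcal R}$ in absolute value, where
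\[
\mathcal R:=\sum_{b=1}^J\int_{I_b}\E\Big\{\psi^2\Big(\sum_{i:\ v_{b-1}<T_i\le s}\frac{e_i}{T_i}\Big)^2\Big\}\,\md s .
\]
By Theorem \ref{t:ibp}(b), and since $v_{b-1}\le n^2$,
\[
\mathcal R\lesssim\sum_{b=1}^J\Big(\varepsilon^2+\frac{\varepsilon\sqrt{1+\varepsilon v_{b-1}}}n\Big)\le3J\varepsilon^{3/2}\lesssim J^{-1/2}.
\]
The right-hand side of \eqref{e:reduce} is therefore $\lesssim J^{-1/4}\le n^{-0.11}$. This proves \eqref{e:goal}.
\end{proof}

\section{Application to flat tori}\label{s:appl}

The Laplace eigenvalues of the flat torus $\R^n/L$ are the numbers $4\pi^2|y|^2$, where $y$ runs over the dual lattice. Berry and Tabor \cite{BerryTabor} predicted Poisson statistics for the high eigenvalues of generic integrable systems, of which flat tori are the basic example. Theorem \ref{t:main} concerns a different regime, namely the bottom of the spectrum in large dimension.

List the positive eigenvalues as $\mu_1\le\mu_2\le\cdots$, counting each pair $\pm y$ once. Define the unfolded eigenvalues by
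\[
\hat\mu_i:=\frac{\omega_n}2\Big(\frac{\mu_i}{4\pi^2}\Big)^{n/2}.
\]
Let $\mathcal S_{n,N}\subset\R^N$ be the set of all vectors $(\hat\mu_1,\ldots,\hat\mu_N)$ that arise from $n$-dimensional flat tori of volume one.

\begin{cor}\label{c:tori}
Let $n\ge3$ and $N\le(1-1/\log n)\,n^2/2$. For the Haar random torus,
\[
\dTV\big((\hat\mu_i)_{i\le N},(\Gamma_i)_{i\le N}\big)\le Cn^{-1/10}.
\]
Moreover,
\[
\P\big((\Gamma_1,\ldots,\Gamma_N)\in\mathcal S_{n,N}\big)\ge1-Cn^{-1/10}.
\]
For $N\ge n(n+1)/2$, the last probability is zero.
\end{cor}

\begin{proof}
The dual of a Haar random lattice is Haar random, so the first bound is Theorem \ref{t:main}(i). The set $\mathcal S_{n,N}$ is a continuous image of $\sX$. It is therefore $\sigma$-compact, and in particular measurable. It always contains $(\hat\mu_i)_{i\le N}$, so the second bound follows from the first. The proof of Theorem \ref{t:main}(ii) shows that $\mathcal S_{n,N}$ is a null set when $N\ge n(n+1)/2$.
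\end{proof}

Thus almost all of the $n(n+1)/2-1$ parameters of a flat torus can be used to prescribe its lowest eigenvalues exactly, for typical prescribed values and with no other eigenvalue in between. Convergence in distribution would not be enough for this conclusion.

\begin{thebibliography}{99}\small

\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.

\bibitem{Barbour} A. D. Barbour. Stein's method and Poisson process convergence. \emph{J. Appl. Probab.} 25A (1988), 175--184.

\bibitem{BarbourBrown} A. D. Barbour and T. C. Brown. Stein's method and point process approximation. \emph{Stochastic Process. Appl.} 43 (1992), 9--31.

\bibitem{BerryTabor} M. V. Berry and M. Tabor. Level clustering in the regular spectrum. \emph{Proc. Roy. Soc. London A} 356 (1977), 375--394.

\bibitem{BSY} O. Bobrowski, M. Schulte and D. Yogeshwaran. Poisson process approximation under stabilization and Palm coupling. \emph{Ann. H. Lebesgue} 5 (2022), 1489--1534.

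\bibitem{DST} L. Decreusefond, M. Schulte and C. Th\"ale. Functional Poisson approximation in Kantorovich--Rubinstein distance with applications to U-statistics and stochastic geometry. \emph{Ann. Probab.} 44 (2016), 2147--2197.

\bibitem{Kim16} S. Kim. On the distribution of lengths of short vectors in a random lattice. \emph{Math. Z.} 282 (2016), 1117--1126.

\bibitem{Kim20} S. Kim. Random lattice vectors in a set of size $O(n)$. \emph{Int. Math. Res. Not.} (2020), 1385--1416.

\bibitem{KlartagPacking} B. Klartag. Lattice packing of spheres in high dimensions using a stochastically evolving ellipsoid. arXiv:2504.05042, 2025.

\bibitem{KlartagPoisson} B. Klartag. Poisson approximation of random lattices. arXiv:2605.10479, 2026.

\bibitem{Meckes} E. Meckes. On the approximate normality of eigenfunctions of the Laplacian. \emph{Trans. Amer. Math. Soc.} 361 (2009), 5377--5399.

\bibitem{Nualart} D. Nualart. \emph{The Malliavin Calculus and Related Topics}. Second edition, Springer, 2006.

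\bibitem{Rogers55} C. A. Rogers. Mean values over the space of lattices. \emph{Acta Math.} 94 (1955), 249--287.

\bibitem{Rogers56} C. A. Rogers. The number of lattice points in a set. \emph{Proc. London Math. Soc.} (3) 6 (1956), 305--320.

\bibitem{Schmidt57} W. M. Schmidt. Mittelwerte \"uber Gitter. \emph{Monatsh. Math.} 61 (1957), 269--276.

\bibitem{Schmidt58} W. M. Schmidt. The measure of the set of admissible lattices. \emph{Proc. Amer. Math. Soc.} 9 (1958), 390--403.

\bibitem{Siegel} C. L. Siegel. A mean value theorem in geometry of numbers. \emph{Ann. of Math.} 46 (1945), 340--347.

\bibitem{Sodergren} A. S\"odergren. On the Poisson distribution of lengths of lattice vectors in a random lattice. \emph{Math. Z.} 269 (2011), 945--954.

\bibitem{SS} A. Str\"ombergsson and A. S\"odergren. On the generalized circle problem for a random lattice in large dimension. \emph{Adv. Math.} 345 (2019), 1042--1074.

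\bibitem{Tropp} J. A. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.} 12 (2012), 389--434.

\bibitem{Vershynin} R. Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.

\bibitem{Yano} K. Yano. On harmonic and Killing vector fields. \emph{Ann. of Math.} 55 (1952), 38--45.

\end{thebibliography}

\end{document}
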